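\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}\newcommand{\om}{\omega}\newcommand{\si}{\sigma}
\newcommand{\cD}{\mathcal D}\newcommand{\cB}{\mathcal B}\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\ord}{ord}

\title{Birkhoff Conjecture on the sphere and the hyperbolic plane,\\ outside a borderline case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The near-boundary Birkhoff conjecture was recently proved in the Euclidean plane \cite{O1,O2}. We study it on the sphere and the hyperbolic plane, with no assumption of symmetry, algebraicity or closeness to a conic. We show that a smooth oval whose billiard is integrable near the boundary is analytic, and that it is an ellipse except possibly in one borderline case. In that case its complexified curvature invariants have a natural boundary, and at distance $\eta$ from it they are $O(\eta^{-2-\eps})$ for every $\eps>0$ but not $O(\eta^{-2})$.
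\end{abstract}

\section{Introduction}

A billiard ball in a convex table moves along geodesics and bounces off the boundary with equal angles. Birkhoff's conjecture says that this motion is integrable only in ellipses. The question is equally natural on all surfaces of constant curvature, since their ellipses are integrable too \cite{Ve}.

Let $\Omega$ be an \emph{oval} in the sphere or the hyperbolic plane, that is, a bounded convex domain with $C^\infty$ boundary of positive geodesic curvature $\kappa$. It is an \emph{ellipse} if, in the standard model in $\R^3$, its boundary lies on a quadratic cone. Let $s$ be the arc length, $\ell$ the perimeter, and $\delta\in(0,\pi)$ the angle between the outgoing velocity and the boundary. The billiard map $T:(s,\delta)\mapsto(s',\delta')$ is an exact symplectic twist map.

\begin{definition}
$\Omega$ is \emph{integrable near the boundary} if every point $(s,\delta)$ with $\delta$ small enough lies on a continuous $T$-invariant graph over the $s$-circle.
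\end{definition}

In the Euclidean plane, Bialy \cite{B1} showed that a foliation of the whole phase cylinder forces a disc. The conjecture was proved near ellipses in \cite{ADK,KS,Ko,Hu}, for centrally symmetric tables foliated up to rotation number $1/4$ by Bialy and Mironov \cite{BM1}, and near such tables by Kaloshin, Koudjinan and Zhang \cite{KKZ}. The preprints \cite{O1,O2} settle the near-boundary version for all smooth Euclidean ovals.

Much less is known in nonzero curvature. A foliation of the whole cylinder again forces a disc \cite{B2}. An integral that is polynomial in the velocity forces a conic, by work of Bolotin, Bialy--Mironov and Glutsyuk \cite{Bo,BM2,Gl}.

Our result is that \emph{a spherical or hyperbolic oval that is integrable near the boundary is an ellipse, unless its curvature has a natural boundary with one borderline rate of growth.} We have not been able to exclude that rate, so the conjecture is not proved in full.

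\subsection{Main result (a technical formulation)}

Let $\varkappa=1$ on the sphere and $\varkappa=-1$ on the hyperbolic plane. The Lazutkin parameter is given by $d\si=\alpha\kappa^{2/3}ds$, with $\alpha$ chosen so that $\si$ has period $2\pi$. With primes for $d/d\si$, put
\begin{equation}\label{qg}
q=\frac{\kappa^{2/3}}{\alpha^2},\qquad g=\frac{q''}{2q}-\frac{q'^2}{4q^2}-\frac{C_0}{q^2},\qquad C_0=\varkappa\alpha^{-6}.
\end{equation}

\noindent\textbf{Example.} $\Omega$ is an ellipse exactly when $2q+g$ is constant (see \S\ref{dual}).

\begin{theorem}\label{main}
Let $\Omega$ be an oval in the sphere or the hyperbolic plane that is integrable near the boundary. Then $\partial\Omega$ is real analytic. Moreover $\Omega$ is an ellipse, unless both of the following hold.
\begin{enumerate}
\item[(1)] $q$ and $g$ are holomorphic in a strip $|\im\si|<H<\infty$, and $q$ continues through no point of its boundary.
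\item[(2)] The maximum $M(\eta)$ of $|q|+|g|$ over $|\im\si|\le H-\eta$ satisfies
\[\limsup_{\eta\to0}\eta^2M(\eta)=\infty,\qquad \lim_{\eta\to0}\eta^{2+\eps}M(\eta)=0\quad\text{for every }\eps>0.\]
\end{enumerate}
\end{theorem}

\begin{remark}
(i) The main work concerns natural boundaries, which a typical analytic table has. The theorem covers every one at which $M(\eta)$ is comparable to a power of $\eta$, is $O(\eta^{-2})$, or exceeds all powers. It leaves open rates such as $\eta^{-2}\log(1/\eta)$.

(ii) By the twist map result in \cite[Appendix D]{KKZ}, one may assume instead that every small rational rotation number has an invariant curve of periodic orbits.

(iii) Several ideas come from \cite{O1,O2}: analyticity from resonant Fourier coefficients, the determination of a chain of reflections by its ends through a coalescing limit, the resulting ban on local continuation, the role of poles, and a Brownian sign test on one periodic curve. Those papers work with the Euclidean support function, and none of their statements is used here. In nonzero curvature there is no global direction angle, and on the sphere there are conjugate points. Lemmas \ref{ode}, \ref{frame} and \ref{pattern} deal with these differences.
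\end{remark}

In \S\ref{aux} we complexify the action-angle variables. In \S\ref{wall}--\ref{lift} we reduce to the case where $q$ and $g$ are entire or have a natural boundary. Fast growth is excluded in \S\ref{fast}, and growth $O(\eta^{-2})$ in \S\ref{slow}. Appendix \ref{appA} proves analyticity, and Appendix \ref{appB} contains the algebra of chains of reflections.

\section{The dual curve and some auxiliary facts}\label{aux}

The letters $C$ and $\gamma$ denote large and small positive constants, and $[v]$ is the class of $v\in\C^3$ in $\mathbb{CP}^2$.

\subsection{The billiard map}\label{dual}

Let $Q(v)=\langle v,v\rangle$ have signature $(+,+,\varkappa)$, extended bilinearly to $\C^3$. The surface lies in $\{Q=\varkappa\}$, and an oriented geodesic is represented by its unit normal $x\in\{Q=1\}$. Let $n(\si)$ represent the tangent geodesic to $\partial\Omega$. The Frenet equations
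\begin{equation}\label{frenet}
\mathbf p_s=\mathbf t,\qquad \mathbf t_s=-\varkappa\mathbf p-\kappa n,\qquad n_s=\kappa\mathbf t
\end{equation}
give $Q(n')=q$ and $s'=\sqrt{|C_0|}/q$, and show that $\det(n,n',n'')$ is constant. We rescale $\det$ so that this constant is $1$. With $e_\pm=\sqrt q\exp(\pm\sqrt{-\varkappa}\,s)$, differentiation gives
\begin{equation}\label{odes}
n'''+(q-g)n'+\tfrac32q'n=0,\qquad q'''=4gq'+2g'q,\qquad e_\pm''=ge_\pm .
\end{equation}
The curve $[n]$, and hence $\partial\Omega$, is a conic exactly when the first operator is a symmetric square. This means $\frac32q'=\frac12(q-g)'$, that is, $2q+g$ is constant.

The geodesics arriving at and leaving the point $\si$ are
\begin{equation}\label{refl}
x_\mp=c\,n\mp\lambda n',\qquad c^2+q\lambda^2=1,
\end{equation}
where $c=\cos\delta$. Thus $x_+=R_nx_-$, with $R_nv=2\langle v,n\rangle n-v$. The invariant area form $\det(x,dx,dx)$ is a multiple of $\lambda\,d\si\wedge(c\,d\lambda-\lambda\,dc)$.

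\subsection{Action-angle variables}

From now on $\Omega$ is integrable near the boundary. The next statement is proved in Appendix \ref{appA}.

\begin{proposition}\label{param}
$\partial\Omega$ is analytic. There are holomorphic functions $\si,\lambda,c,x$ of $(\theta,\om)$ on $\{|\im\theta|<2r_0,\ |\om|<2r_0\}$, for some $r_0>0$, real for real arguments, such that
\begin{equation}\label{conj}
x(\theta\pm\om/2,\om)=c\,n(\si)\pm\lambda n'(\si).
\end{equation}
The functions $\si-\theta,\lambda,x$ are $2\pi$-periodic in $\theta$, and the first has mean zero. Moreover $x$ is even in $\om$, and
\[\si=\theta+\sum_{j\ge1}a_j\om^{2j},\qquad \lambda=\frac\om2\Big(1+\sum_{j\ge1}l_j\om^{2j}\Big).\]
The Jacobian $\det(x,x_\theta,x_\om)=\beta(\om)$ depends only on $\om$ and vanishes only at $0$.
\end{proposition}

Give $q$, $g$ weight $2$ and $d/d\si$ weight $1$. By \eqref{odes} and \eqref{refl}, the Taylor coefficients of $T$ in $\lambda$ are weighted homogeneous polynomials in $q,g$ and their derivatives. The step in $\si$ is $2\lambda+\frac13(q+2g)\lambda^3+O(\lambda^4)$. So \eqref{conj} expresses $a_j'-l_j$, and the Jacobian identity expresses $a_j'+(2j+2)l_j$, through $q,g,\beta$ and earlier coefficients. We call this \emph{the recursion}. For $j=1$ it reads $a_1'-l_1=(q+2g)/24$ and $a_1'+4l_1=-q/8+\text{const}$. Hence
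\begin{equation}\label{a1}
120\,a_1'=q+8g+\text{const}.
\end{equation}

For $|\om|<r_0$, let $b(\om)$ be the supremum of the $y$ such that $x$ continues meromorphically to a neighbourhood of $\{0\le\im\theta\le y\}\times\{\om\}$. Domains of meromorphy are pseudoconvex (Levi; see \cite{Siu}), so $b$ is superharmonic or identically $+\infty$. We call $\{\im\theta=b(\om)\}$ the \emph{wall}, and put $b_-=b-|\im\om|/2$. We write
\[x_j=x(\theta+j\om,\om),\qquad \si_j=\si(\theta+(j-\tfrac12)\om,\om),\qquad n_j=n(\si_j),\]
and define $\lambda_j$ like $\si_j$. Thus $x_j=R_{n_j}x_{j-1}$.

\subsection{Continuation where $q$ and $g$ are small}

Consider a sequence of rescalings
\[\theta=\theta_\nu+L_\nu Z,\quad \om=r_\nu w,\quad \si=\theta_\nu+L_\nu S,\quad \lambda/c=r_\nu V/2,\qquad \eps_\nu=r_\nu/L_\nu\to\eps<\infty.\]
A convex domain $U$ is \emph{quiet} if $r_\nu^2q$ and $r_\nu^2g$ tend to $0$ locally uniformly for $S\in U$. In the variable $\si/r_\nu$ the equation for $n$ then tends to $n'''=0$, which describes a parabola. By the implicit function theorem, $T$ has a holomorphic branch
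\begin{equation}\label{near}
(S,V)\longmapsto(S+\eps_\nu V,\,V)+o(\eps_\nu),
\end{equation}
locally uniformly where $V\ne0$ and $S,S+\eps V\in U$. The error in $V$ is $o(\eps_\nu)$ because, by symmetry, $V$ is conserved when $q,g$ are constant, and over one step $r_\nu^2q$ and $r_\nu^2g$ are constant up to $o(\eps_\nu)$. This is the only branch whose step, divided by $\eps_\nu$, stays in a compact subset of $\C^*$. In particular, wherever our solution satisfies $S\to Z$, it also satisfies $V\to w$ and follows \eqref{near}.

We use the cross theorem \cite{JP}. Let $U_0\subset U$ and $W_0\subset W$ be open subsets of planar domains, with relative extremal functions $h_{U_0}$ and $h_{W_0}$. A function holomorphic on $(U_0\times W)\cup(U\times W_0)$ extends, with the same supremum, to $\{h_{U_0}(Z)+h_{W_0}(w)<1\}$.

\begin{lemma}\label{channel}
Let holomorphic maps $u_\nu$ tend to the identity on $U_0\times\{|w|<R\}$, and conjugate $(Z,w)\mapsto(Z+\eps_\nu w,w)$ to maps of the form \eqref{near} on $U\supset U_0$. Then, for large $\nu$, the $u_\nu$ continue to any given compact subset of the following sets, and tend to the identity there.
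\begin{enumerate}
\item[(a)] $\{|Z|<1+\gamma_0\}\times\{|w|<R/2\}$, if $\eps=0$, $U_0=\{|Z|<1\}$ and $U=\{|Z|<2\}$. Here $\gamma_0>0$ is absolute.
\item[(b)] $U\times\{|w|<R\}$, if $U=\{\im Z<0\}$ and $U_0=\{\im Z<-C\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Iterating \eqref{near} or its inverse $O(1/\eps_\nu)$ times continues $u_\nu(\cdot,w)$ from $U_0$ along segments of direction $\pm w$ in $U$, with total error $o(1)$.

(a) Let $|Z_0|=1$. For $w$ near $RZ_0/2$, this reaches the convex hull of $U_0$ and a small disc about $Z_0$. The extremal function of $U_0$ in this hull tends to $0$ at $Z_0$. So the cross theorem gives a neighbourhood of $Z_0$ for all $|w|<R/2$.

(b) It reaches all of $U$ for $w\in W_0=\{\im w\neq0\}$, and $h_{W_0}=0$.

In both cases the cross theorem is applied to exhausting relatively compact subsets.
\end{proof}

If $n$ is holomorphic on a disc, then that disc is quiet for fixed $L_\nu$ and $r_\nu\to0$. Repeated use of (a) therefore gives:
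\begin{equation}\label{prop}
\text{$x$ continues holomorphically along every path in $\{\om=0\}$ along which $n$ does.}
\end{equation}

\section{Proof of Theorem \ref{main}}

\subsection{The wall cannot be crossed for real $\om$}\label{wall}

Let $K$ be the differential field, with derivations $\partial_\theta,\partial_\om$, generated by $\om$ and all the $x_j$, $j\in\Z$. Appendix \ref{appB} proves the following.

\begin{proposition}\label{alg}
(i) If $i<j<k$, then $x_j$ is algebraic over the differential field generated by $\om,x_i,x_k$.

(ii) A differential embedding of $K$ into an algebraic closure that fixes $\C(\om)$ and all but finitely many $x_j$ is the identity.
\end{proposition}

\begin{proposition}\label{patch}
Let $\om_0$ be real. If $x$ continues meromorphically, in both variables, along one vertical segment from height $0$ to height $y$ in $\{\om=\om_0\}$, then $b(\om_0)>y$.
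\end{proposition}

\begin{proof}
The hypothesis is open in $(y,\om_0)$. A segment with a countable set removed is not thin at its points \cite{Ra}, so $b(\om_0)$ is the lower limit of $b$ along real $\om\notin2\pi\mathbb Q$. We may therefore assume $\om_0\notin2\pi\mathbb Q$.

Suppose $b(\om_0)\le y$. Call a point of the circle $\{\im\theta=b(\om_0),\ \om=\om_0\}$ regular if $x$ continues meromorphically to it. Regular points form a nonempty open set, so every orbit of the rotation by $\om_0$ contains them in its past and in its future. By Proposition \ref{alg}(i), at every point of the circle $x$ is algebraic over the field of meromorphic germs.

Outside a finite subset of the circle, the only possible branch curve is $\{\om=\om_0\}$. But $x$ is single valued around that curve below the wall. So only finitely many points are not regular.

At such a point, some automorphism over the meromorphic germs moves $x_0$. It commutes with the derivations and fixes all but finitely many $x_j$, contrary to Proposition \ref{alg}(ii). Hence the whole circle is regular, contrary to the definition of $b$.
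\end{proof}

Let $H\le\infty$ be maximal such that $[n]$ is holomorphic on $|\im\si|<H$. Since $Q(n)=\det(n,n',n'')=1$, the vector $n$ is meromorphic there, and so are $q$ and $g$. By \eqref{prop} and Proposition \ref{patch},
\begin{equation}\label{natural}
b(0)=H,\quad\text{and if $H<\infty$ then $[n]$ continues through no boundary point.}
\end{equation}
By \eqref{qg} and \eqref{odes}, neither does $q$.

\subsection{A pole forces an ellipse}

\begin{proposition}\label{pole}
If $n$ has a pole in $|\im\si|<H$, then $\Omega$ is an ellipse.
\end{proposition}

\begin{proof}
Translate a pole to $0$. In suitable linear coordinates the components of $n$ have three distinct integer orders $r_i$. Their sum is $3$ and one is negative. By Fuchs's criterion, $q=q_0\si^{-2}+\dots$ and $g=g_0\si^{-2}+\dots$. The second equation in \eqref{odes} gives $q_0(g_0-2)=0$. The indicial equation of the first then leaves two cases:
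\begin{itemize}
\item[(A)] $g_0=2$, $q_0=-\mu^2$, with orders $-\mu,\mu,3$, where $\mu\ge1$ and $\mu\ne3$;
\item[(B)] $q_0=0$, with orders $0,r,r'$, where $r\le-1$ and $r'=3-r$.
\end{itemize}
By \eqref{natural}, $x$ is meromorphic near $(0,0)$. By the recursion, the coefficient of $\om^{2j}$ in its $i$-th component has order at least $r_i-2j$. Clearing denominators shows that the leading homogeneous part is $\om^{r_i}X_i(\xi)$, where $\xi=\theta/\om$ and $X_i\sim\xi^{r_i}$ is \emph{rational}.

These parts satisfy \eqref{conj} and the Jacobian identity for the curve $(\si^{r_1},\si^{r_2},\si^{r_3})$, with an algebraic function $\si(\xi)\sim\xi$ whose expansion at infinity is odd. By the recursion, all their coefficients are real. Subscripts $\pm$ mean evaluation at $\xi\pm\frac12$.

\emph{Case (B).} Let $X,Y$ be the components of orders $r,r'$. Then
\[X_\pm=\si^r(1\pm r\lambda/\si),\qquad Y_\pm=\si^{r'}(1\pm r'\lambda/\si),\qquad r'X'Y-rXY'=\text{const}\ne0.\]
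Take a pole of $X$ with largest real part. At the corresponding point $X_-$ has a pole and $X_+$ does not. So $m=\ord\si>0$ and $\lambda/\si\to-1/r$, whence $\ord Y_+=r'm$. The last identity forces $r'm=1$. Then $\ord X_-=r/r'$ is not an integer, which is absurd.

\emph{Case (A).} Let $\zeta,p$ be the components of orders $\mu,3$, and let $\tau=c+\mu\lambda/\si$. Then
\[\zeta_\pm=\si^\mu\tau^{\pm1},\qquad 2\mu p_\pm=\si^3\big((\mu+3)\tau^{\pm1}+(\mu-3)\tau^{\mp1}\big),\qquad 3p\zeta'/\zeta-\mu p'=\text{const}\neq0.\]
By the last identity, $p$ has a simple zero at each zero of $\zeta$, and is holomorphic where $\zeta\neq0,\infty$. With $m_\pm=\ord\zeta_\pm$, the first two give
\begin{equation}\label{ord}
\ord p_\pm\ge\frac{3(m_++m_-)}{2\mu}-\frac{|m_+-m_-|}2,\quad\text{with equality if }m_+\ne m_-.
\end{equation}
If $\mu\ge4$, a zero of $\zeta$ with largest real part gives $m_->0\ge m_+$. Then $\ord p_-<0$, a contradiction.

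If $\mu=2$, then $\si=(p_++p_-)/(\zeta_++\zeta_-)$ is rational and odd, so it has a zero or pole at $0$. As $\si^4=\zeta_+\zeta_-$, there is a largest real zero or pole $\xi_0$ of $\zeta$. By \eqref{ord} at $\xi_0+\frac12$, it is a zero of order $4$. By \eqref{ord} at $\xi_0-\frac12$, we have $\zeta(\xi_0-1)\ne0,\infty$.

So $\si_+$ and $\si_-$ have simple zeros at $\xi_0$. Both solve $4p=5\si\zeta-\si^5/\zeta$. The leading coefficients at $\xi_0$ of the five roots differ by the fifth roots of unity, and ours are both real. Hence $\si_+\equiv\si_-$, which is absurd.

So $\mu=1$. The solution of the recursion is $\zeta=\xi$, $p=\xi^3-\xi$, $\si=\sqrt{\xi^2-1/4}$.

Near the pole, $[n]$ has degree one or two onto its image. If the degree were one, some rational function $F$ on $\mathbb{CP}^2$ would satisfy $F([n(\si)])=\si+O(\si^2)$. The meromorphic germ $F([x_++x_-])$ would then have the irrational leading part $\om\sqrt{\xi^2-1/4}$. So $n\circ\iota=\pm n$ for a nontrivial local involution $\iota$. The Wronskian gives $(\iota')^3=\pm1$, so $\iota(\si)=-\si$.

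Thus $q$ and $g$ are even about each pole, and $2q_0+g_0=0$. Therefore $2q+g$ is holomorphic in the strip. It is even about a pole and about the conjugate pole, so it has an imaginary period. Hence it is constant.
\end{proof}

\subsection{Continuation of the impact points}\label{lift}

Assume from now on that $\Omega$ is not an ellipse. Then $n,q,g$ are holomorphic for $|\im\si|<H$, and $q$ is not constant.

\begin{lemma}\label{trig}
$q$ is not a trigonometric polynomial.
\end{lemma}

\begin{proof}
If $q$ has degree $d\ge1$, then \eqref{qg} is meromorphic on $\C$, so $H=\infty$. Also $g\to-d^2/4$ at both ends, so $g=-d^2/4$. Comparing $e_\pm$ with the solutions of this equation gives $\varkappa=1$ and $\ell=\pi d$. A spherical oval has $\ell<2\pi$, so $d=1$. This contradicts the four-vertex theorem.
\end{proof}

\begin{lemma}\label{sigma}
On $D=\{-b_-(\bar\om)<\im\theta<b_-(\om)\}$ the functions $\si,\lambda,x(\theta\pm\om/2,\om)$ are holomorphic, and $|\im\si|<H$. For $\om\ne0$ we have $\lambda\ne0$, and $\si_1-\si_0\notin2\pi\Z$ where both terms are defined.
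\end{lemma}

\begin{proof}
The map $[x_++x_-]$ is meromorphic on $D$, and equals $[n(\si)]$ near the real domain. The identity $d\si^3=\det(n,dn,d^2n)$ shows that $d\si$ is algebraic over the meromorphic functions on $D$. So $\si$ continues as a submersion along all paths off a divisor. By \eqref{natural} it never reaches the boundary of the strip.

Suppose $\si$ is unbounded on a generic disc transverse to the divisor. It then has a logarithmic or polar singularity. Its values cover a half-plane, in which $[n]$ has a limit far from the edge. If the half-plane is not horizontal, periodicity makes $[n]$ constant. If it is horizontal, $[n]$ is rational in $e^{i\si}$, contrary to Lemma \ref{trig}.

So $\si$ has a finite limit, which is interior by the open mapping theorem. Since $[n]$ is an immersion, $\si$ is holomorphic there. Sets of codimension two are removable and $D$ is simply connected, so $\si$ is holomorphic on $D$.

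Now $R_{n(\si)}$ is holomorphic and invertible. A pole of $x$ with $\im\om\ne0$ would propagate under $\theta\mapsto\theta\mp\om$ down to $|\im\theta|\le r_0$. A polar curve inside $\{\im\om=0\}$ is a slice $\om=\text{const}$, which also gets there. So there are no poles, and $\lambda=\det(n,x_+,n'')$ is holomorphic. It does not vanish, because $\beta(\om)\neq0$.

Finally, $\si_0$ and $\si_1$ are simple roots of $\det(n(\si),n'(\si),x_0)=0$. If they were congruent at one point, they would be congruent identically.
\end{proof}

Let $r(y)$ be the largest $r\le r_0$ such that $b_->y$ on $\{|\om|<r\}$. Since $b_-$ is superharmonic, $\Phi=-\log r(\cdot)$ is convex and nondecreasing on $(0,H)$.

If $H<\infty$, then $b_-\le H$, because $\si-\theta$ has mean zero. In that case put
\[\Delta(r)=H-\min_{|\om|\le r}b_-.\]
It tends to $0$ with $r$, and the mean value inequality for $b$ gives $\Delta(r)\ge r/\pi$.

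\begin{lemma}\label{bound}
Let $r\le r(y)$ and $0<4h<y$. If $H<\infty$, put $\Lambda=H-y$ and $r'=r/2$. If $H=\infty$, assume $h\ge2r$, and put $\Lambda=(1+1/h)\log^2r$ and $r'=r/(C|\log r|)$. Then
\begin{align*}
|\si-\theta|&\le C\Lambda|\om/r|^2&&(|\im\theta|\le y-h,\ |\om|\le r'),\\
|q|+|g|&\le C\big(\Lambda h^{-1}r^{-2}+h^{-2}+1\big)&&(|\im\si|\le y-3h).
\end{align*}
\end{lemma}

\begin{proof}
If $H<\infty$, then $\im(\si-\theta)<H-y$ on the line $\im\theta=y$. Apply the Borel--Carath\'eodory inequality in $\om$, and then the maximum principle in $\theta$.

If $H=\infty$, then $f=\si_1-\si_0$ omits $2\pi\Z$ for $\om\ne0$. By Schottky's theorem $|f|\le C$ for $|\om|\le r/2$ and $|\im\theta|\le y-r$. Borel--Carath\'eodory for $\log(f/\om)$ gives $|f|\le C|\om|$ for $|\om|\le2r'$. The $k$-th Fourier coefficient of $f$ is $2i\sin(k\om/2)$ times that of $\si-\theta$. Also $|\sin(k\om/2)|\ge\gamma r'$ on some circle of radius in $[r',2r']$. Summing over $k$ gives $|\si-\theta|\le C(1+1/h)$, and Schwarz's lemma gives the first bound.

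By \eqref{a1} and Cauchy's estimates, $q+8g$ obeys the second bound for $|\im\si|\le y-2h$. By \eqref{qg},
\[q^3=q^2(q+8g)-4qq''+2q'^2+8C_0.\]
On a disc of radius $h$, let $d$ be the distance to the boundary, and let $R$ be the maximum of $d^2|q|$. At the maximum point, $|qq''|+|q'|^2\le C|q|^3/R$. So either $R\le C$, or $|q|\le C(|q+8g|+1)$ at that point. Either way $q$ obeys the second bound at the centre.
\end{proof}

\begin{lemma}\label{quiet}
Let $H<\infty$, $\im\theta_\nu=H$ and $L_\nu\to0$. Suppose that, for each $R\ge1$, $\Delta(Rr_\nu)\le CRL_\nu$ for large $\nu$. If $\{\im Z<0\}$ is quiet, then $(S,V)$ continues to compact subsets of $\{\im Z<0\}\times\C$ and tends to $(Z,w)$.
\end{lemma}

\begin{proof}
On $\{\im Z<-C\max(1,|w|)\}$ we have $\im S<0$ and $S(Z,0)=Z$, so the functions $S$ form a normal family. Take a limit. By \eqref{near}, the limit of the step $(S(Z+\eps_\nu w,w)-S(Z,w))/\eps_\nu$ is invariant under $Z\mapsto Z+\eps w$, or is independent of $Z$ if $\eps=0$. Expanding in powers of $w$ gives $S=A(w)Z+B(w)$.

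Since $\im S<0$, the function $A$ is real, so $A=1$. Then $B$ is even and entire, with $B(0)=0$ and $\im B\le C\max(1,|w|)$. So $B=0$, and Lemma \ref{channel}(b) applies.
\end{proof}

\subsection{Fast growth is impossible}\label{fast}

Relation \eqref{qg} alone prevents $|q|+|g|$ from being uniformly large along a horizontal line.

\begin{lemma}\label{ode}
For each $\eps>0$ there is $\eps'>0$ with the following property. Suppose that $\log M\ge(1+y)/\eps'$, $h\ge M^{-1+\eps}$ and $10h<y<H-10h$. Suppose also that $|q|,|g|\le M^{2+\eps'}$ for $|\im\si-y|\le10h$. Then $|q|,|g|\le M^{2-\eps'}$ on some disc of radius $h$ centred on the line $\im\si=y$.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $\eps'\to0$. All discs below are centred on the line.

Suppose $M^{-1/2}\le\max|q|\le M^{2-\eps'}$ on a disc of radius $h$. Then $\max|g|\ge M^{2-\eps'}$ on it. Rescale the concentric disc of radius $5h$ to unit size, and pass to a subsequence. Then $\log|g|/\log M\to2$ in measure, and $\log|q|/\log M$ tends to a subharmonic function $u$ with $\sup u\ge-1/2$.

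By the Poisson--Jensen formula, $|q'/q|^2+|q''/q|\le h^{-2}\log^CM\le M^{2-\eps}$ outside a set of relative area $o(1)$. So \eqref{qg} forces $u\le-1$, a contradiction. By continuity in the centre, either $\max|q|<M^{-1/2}$ on every disc of radius $h$, or $\max|q|>M^{2-\eps'}$ on every one. The first is impossible, since the horizontal mean of $\log|q|$ is convex and even.

Take centres spaced by $h$ along a segment of length about $4\pi+2h$. By Cartan's minimum modulus lemma, there is a circle of radius in $[h,3h/2]$ about each centre on which $|q|\ge M^{2-o(1)}$. Consecutive circles meet. Since $s'=\sqrt{|C_0|}/q$, the ratio $e_+/e_-$ is constant on their union up to a relative error $M^{-2+o(1)}$.

As $e_+e_-=q$, some solution $e=ae_+-a^{-1}e_-$ is at most $M^{-1+o(1)}$ on the circles, and hence inside them. The Wronskian of $e(\si)$ and $e(\si+2\pi)$ is then at most $M^{-2+o(1)}/h\to0$. But it is a fixed nonzero multiple of $\sinh(\sqrt{-\varkappa}\,\ell)$. So this number is zero, and $|e|$ is periodic.

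The horizontal mean of $\log|e|$ is now convex. Since $\max(|a|,|a|^{-1})\ge1$, its value at height $y$ is at least $-C(1+y)$, uniformly in $a$. Thus $\log M\le C(1+y)$, a contradiction.
\end{proof}

\begin{proposition}\label{growth}
$H<\infty$, and $M(\eta)=O(\eta^{-2-\eps})$ for every $\eps>0$.
\end{proposition}

\begin{proof}
\emph{Step 1: growth faster than any power.} Put $\Psi(y)=\log\frac H{H-y}$ if $H<\infty$, and $\Psi(y)=y$ otherwise. Suppose $\Phi/\Psi$ is unbounded as $y\to H$. Let $\eps'$ correspond to $\eps=1/2$ in Lemma \ref{ode}, and let $R\to\infty$.

Start at the first $y\ge\min(1,H/2)$ with $\Phi(y)=R\Psi(y)$. Take $h=(H-y)/100$, or $h=y/100$ if $H=\infty$. As long as $\Phi(y+20h)>(1+\eps'/4)\Phi(y)$, replace $(y,h)$ by $(y+20h,h/2)$. The process stops, since $\Phi$ is locally bounded.

Each replacement multiplies $\Phi$ by at least $1+\eps'/4$, and by convexity leaves $J:=\Phi(y)-\Phi(y-h)\ge\gamma\Phi(y)$. Initially $J\ge\gamma R$, and even $J\ge\gamma\Phi(y)$ if $H=\infty$. So at the final pair, with $\Lambda$ as in Lemma \ref{bound} for $r=r(y)$,
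\[1+y+\log^+(1/h)=o(\Phi(y)),\qquad 1+\log^+(\Lambda/h)=o(J).\]

Put $M=1/r$. Lemma \ref{bound} at height $y+20h$ gives the hypothesis of Lemma \ref{ode}. So there is a quiet disc of radius $h$ centred at some $\theta_0$ of height $y$. For fixed $0<\tau<1$, convexity gives $r(y-\tau h)\ge e^{\tau J}r$. By Lemma \ref{bound} again, $\si-\theta=o(h)$ for $|\om|\le r$ and $|\im\theta|\le y-2\tau h$.

Apply Lemma \ref{channel}(a) with centre $\theta_0-ih/4$ and $L=h/4$, and then Proposition \ref{patch}. We get $b\ge y+\gamma h$ on $(-r/2,r/2)$. Since $b\ge y$ on $|\om|<r$, the two-constants theorem in the half-discs gives $b_-\ge y+\gamma'h$ for $|\om|\le r/4$. So $\Phi(y+\gamma'h/2)\le\Phi(y)+\log4$. As $J\to\infty$, this contradicts convexity.

Hence $\Phi\le C\Psi$ near $H$. If $H=\infty$, Lemma \ref{bound} makes $q$ a trigonometric polynomial, contrary to Lemma \ref{trig}. So $H<\infty$.

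\emph{Step 2: power growth.} Let $r_k=r(H-2^{-k})$, so that $\Delta(r_k)=2^{-k}$, and let $A_k=2^{-k}/r_k$. By Step 1 and Lemma \ref{bound},
\begin{equation}\label{Ak}
\pi^{-1}\le A_k\le2^{Ck},\qquad M(2^{2-k})\le Cr_k^{-2}=C4^kA_k^2 .
\end{equation}
Suppose $\phi_k=\log_2A_k-\eps k$ is unbounded above for some $\eps>0$. Start at a record index of $\phi$, and pass to the maximizer of $\phi_k-2Ck$ among the indices from there on. This is again a record index. So there are arbitrarily large $k$ with
\[A_k\ge2^{\eps k},\qquad A_{k-j}\le2^{-\eps j}A_k,\qquad A_{k+j}\le2^{C'j}A_k\quad(j\ge0).\]

Rescale with $L=2^{-k}$ and $r=r_k$. Then $\Delta(Rr)\le CR^{1/(1+\eps)}L$ for $R\ge1$. By \eqref{Ak}, $r^2q$ and $r^2g$ form normal families on $\{\im Z<0\}$, for any centres on the line $\im\theta=H$.

Lemma \ref{ode}, with $M=1/r$ and $h=L$, gives a disc at depth $20L$ on which they tend to $0$. Centre the rescaling above that disc. The whole half-plane is then quiet. By Lemma \ref{quiet} and Proposition \ref{patch}, the subharmonic functions $(H-b_-(rw))/L$ tend to $0$ on $[-R,R]$, for each $R$.

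The two-constants theorem bounds them by $CR^{1/(1+\eps)-1}+o(1)$ on $|w|\le1$. But their maximum there is $1$, a contradiction for large $R$. So $A_k=O(2^{\eps k})$, and \eqref{Ak} finishes the proof.
\end{proof}

\subsection{Inverse square growth is impossible}\label{slow}

Write $\eta(\si)=H-|\im\si|$. In this subsection we assume
\begin{equation}\label{F}
|q|+|g|\le C\eta^{-2}
\end{equation}
and derive a contradiction. The \emph{cell} of a point is the disc of radius $\eta/2$ about it. Rescaled to a cell, the equations \eqref{odes} have bounded coefficients. So their nonzero solutions form compact families up to scalars, and $n,n',n''$ are $O(\eta^{-C})$.

We use two standard facts \cite{Du}. A holomorphic function of planar Brownian motion is a Brownian motion run with its quadratic variation as clock. If the function is not identically zero, it almost surely does not tend to zero.

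\subsubsection{Two properties of the boundary curve}

\begin{lemma}\label{frame}
Let $B_t$ be a Brownian motion in the strip, and let $\tau_m$ be the first time at which $\eta=e^{-m}$. Then $\mathbb E\sup_{t\le\tau_m}\log^+\|n(B_t)\|=o(m)$.
\end{lemma}

\begin{proof}
Let $z_0=B_0$, and let $z_{i+1}$ be the exit point from the cell of $z_i$. Almost surely $\log\eta(z_i)\sim-\gamma i$. By compactness, $\log|q(z_i)|$ is a submartingale whose increments have bounded conditional variance. So almost surely $|q(z_i)|\ge\eta(z_i)^{o(1)}$.

Again by compactness, there is a path through the successive cells, of length $O(\eta)$ in each, on which $|q|\ge\eta^{o(1)}$. Along it, $s$ converges with error $O(\eta^{1/2})$. Hence $\sqrt q=ae_+(1+O(\eta^{1/2}))$ for a random constant $a\ne0$. By \eqref{F}, $\eta|e_+|$ is bounded on the path, and therefore on the cells. Moreover
\[\psi:=\int\kappa\,ds=\int\sqrt q\,d\si=a\int e_+\,d\si+O(1).\]
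The primitive of $e_+$ is holomorphic on the strip. At the points $z_i$ it is a martingale with almost surely bounded predictable bounds on its increments. So it is $o(i)$, and $\psi=o(\log(1/\eta))$ along the path.

Now factor the rotation by $\psi$ out of \eqref{frenet}. Gronwall's inequality bounds the frame by $Ce^{|\psi|}\exp\big(C\int e^{2|\psi|}|ds|\big)=\eta^{-o(1)}$. The same bound holds for $n$ on the whole cells. Dominated convergence finishes the proof.
\end{proof}

\begin{lemma}\label{row}
Fix $K>1$, and let $p(\eta)$ be the proportion of the line $\im\si=H-\eta$ on which $K^{-1}\le|q|\le K$. Then $\liminf_{\eta_1\to0}\eta_1^{-2}\int_0^{\eta_1}\eta\,p(\eta)\,d\eta=0$.
\end{lemma}

\begin{proof}
First, $\Delta(r)\le Cr$. Otherwise take record values $r_\nu\to0$ of $\Delta(r)/r$, and let $L_\nu=\Delta(r_\nu)$. By \eqref{F} the half-plane is quiet for every choice of centres. Lemma \ref{quiet} then gives $\Delta(r_\nu)=o(L_\nu)$, which is absurd.

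Second, no half-plane is quiet with $r_\nu=L_\nu\to0$ and $\im\theta_\nu=H$. Otherwise, by Lemma \ref{quiet} and \eqref{conj}, $x$ continues to large compact subsets of $\{\im Z<|\im w|/2\}$. The function $\phi(w)=i(1-2w^2)/8$ satisfies $\im\phi<|\im w|/2$ on $|w|=1$. Hartogs's theorem, applied to $x$ at $(Z+\phi(w),w)$, continues $n$ above $\im Z=0$. This contradicts \eqref{natural}.

Suppose the lemma fails. Then the averages of $p$ with respect to $d\eta/\eta$ do not tend to $0$. To each point $z$ attach the pair $(q,\eta(z)^2g)$, viewed in the coordinate $(\si-z)/\eta(z)$. Record $q$ by its projective class and by the logarithm of its norm on the cell, taken in $[-\infty,\infty]$. These pairs lie in a compact space.

Near the boundary, the walk $z_i$ of Lemma \ref{frame} preserves the measure $d(\operatorname{Re}z)\,d\eta/\eta$. Averaging gives a stationary measure on limit pairs. It gives positive mass to the invariant set where the logarithm of the norm is finite.

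On that set $U_i=\log|q(z_i)|$ is a stationary submartingale with integrable increments. Integrable increments of a stationary sequence have mean zero. Applying this to $U_i$ and to $\sqrt{1+U_i^2}$ shows that $U_{i+1}=U_i$. So the limit $q$ is a nonzero constant. By \eqref{odes} the limit $g$ is constant, and by \eqref{F} it is $0$. This gives a quiet half-plane with $r_\nu=L_\nu$, a contradiction.
\end{proof}

\subsubsection{One periodic curve}

Let $2\pi/k$ be the least period of $q$. Take a large multiple $N$ of $2k$ and set $\om=2\pi/N$. We work on the strip $|\im\theta|<b(\om)\le H$, with indices modulo $N$. Dots denote $\partial_\theta$. The numbers $\lambda_j$ and $\eta_j=\eta(\si_j)$ have period $N/k$ in $j$.

Unfolding the polygon shows that $\Pi=R_{n_N}\cdots R_{n_1}$ translates along $x_0$ by the perimeter of the polygon. This perimeter is constant and lies in $(0,\ell)$. So $\Pi+\Pi^{-1}$ equals $2$ on $x_0$, and equals a constant other than $2$ on $x_0^\perp$. Consequently
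\begin{equation}\label{poly}
\text{$x_j\otimes x_j$ and $(\Pi-1)^{-1}|_{x_0^\perp}$ are polynomial in $n_1,\dots,n_N$.}
\end{equation}

Run a Brownian motion in the $\theta$-strip until it exits. Each $\si_j$ converges almost surely, since its imaginary part is bounded. Say that $j$ \emph{escapes} if $\eta_j\to0$.

\begin{lemma}\label{escape}
Almost surely some index escapes.
\end{lemma}

\begin{proof}
Suppose none does. Then the $x_j$ converge by \eqref{poly}, and the $\lambda_j$ have nonzero limits. So our branch of $T^N$ is holomorphic near $\lim x_0$. Differentiating $T^Nx_0=x_N$ gives
\[(DT^N-1)\xi=N\beta^{-1}\det(x_0,\dot x_0,\xi)\,\dot x_0 .\]
Hence $\dot x_0$ has a limit, almost surely nonzero. The same formula gives $\dot x_0$ as a holomorphic vector field near $\lim x_0$. So the curve $x_0$ continues through the exit point, as a curve of fixed points of $T^N$.

Choose coordinates $(z,E)$ in which this curve is $(\theta,0)$ and the area form is $\beta\,dz\wedge dE$. Below the wall, $x(\theta,\om+w)=(\theta+O(w),w+O(w^2))$. Therefore $T^N=(z+NE+O(E^2),E+O(E^3))$, first below the wall and then by continuation. After scaling $E$ and $w$, this has the form \eqref{near}. Lemma \ref{channel}(a) continues $x$ through the wall, contrary to Proposition \ref{patch}.
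\end{proof}

Let $u_j=\lambda_jn'(\si_j)=(x_j-x_{j-1})/2$. For $v\in\C^N$, consider the periodic solution $\xi_j\in x_j^\perp$ of
\[\xi_j=R_{n_j}\xi_{j-1}+2v_j\big(\langle x_{j-1},u_j\rangle n_j+\langle x_{j-1},n_j\rangle u_j\big),\]
and put $t_j=\det(n_j,u_j,\xi_j)$. By \eqref{poly}, $\xi$ and $t$ are linear in $v$, with coefficients polynomial in the $x_i,n_i$. Differentiating \eqref{conj} shows that along our curve
\begin{equation}\label{tv}
\xi_j=\dot x_j,\qquad v_j=\dot\si_j/\lambda_j,\qquad t_j=\lambda_j^3v_j,\qquad \dot\si_j^3=t_jv_j^2 .
\end{equation}

A \emph{pattern} labels each index ordinary, flat or pinned. It has period $N/k$, and not all its indices are ordinary. It defines $N$ linear equations for $v$: $t_j=\lambda_j^3v_j$ for ordinary $j$, $v_j=0$ for flat $j$, and $t_j=0$ for pinned $j$. Let $\cD(\theta)$ be their determinant.

\begin{lemma}\label{pattern}
For large $N$, no determinant $\cD$ vanishes identically.
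\end{lemma}

\begin{proof}
For real $\theta$, a solution is a Jacobi field along the polygon. It reflects in the true mirror at ordinary vertices and in a geodesic mirror at flat ones, and it vanishes at pinned ones. Each chord contains one interior zero of the field $\dot x$, its caustic point. Call a field on a chord \emph{good} if it has no zero on the closed arc from the caustic point to the end.

An ordinary reflection acts on the projective line of fields, preserving orientation. It sends the field vanishing at the end to the one vanishing at the next start, and it preserves caustic points. So it sends good fields to fields vanishing strictly between the start and the caustic point. These are good.

A flat reflection just continues the field along the unfolded geodesic. Consider the broken line made of the chords adjacent to a maximal run of flat indices. Suppose a field vanishes on its first chord, at or before the caustic point. Then it is good on the last chord, unless these two chords contain conjugate points. That exception requires $\varkappa=1$ and a broken line of length in $[\pi,\pi+C/N]$.

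Suppose no run is exceptional. If some index is pinned, a nonzero field leaving it cannot vanish at the next pinned vertex. If none is pinned but some is ordinary, the return map sends a closed projective interval into its interior. It is then hyperbolic and has no periodic field. If all indices are flat, then $v=0$. In each case $\cD(\theta)\ne0$.

Now suppose some $\cD\equiv0$ for infinitely many $N$. For every real $\theta$ some run is exceptional, and boundedly many runs are long enough to be so. Letting $N\to\infty$ and using analyticity, we find $a\in(0,2\pi/k]$ with $s(\si+a)-s(\si)\equiv\pi$. Then $a$ is a period of $q$, so $a=2\pi/k$ and $\ell=k\pi$. Thus $k=1$ and $\ell=\pi$. But then the polygon is shorter than $\pi$, and no run is exceptional.
\end{proof}

Fix such an $N$; constants may now depend on it. Start the Brownian motion at a real point where no $\cD$ vanishes.

\begin{lemma}\label{dom}
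Let $\cB$ be a proper set of indices with period $N/k$. Let $G\ge2$ bound all $\|x_j\|$ and $\|n_j\|$, all $|\lambda_j|$ with $j\in\cB$, and $1/|\cD|$ for all patterns with ordinary set $\cB$. Then
\[\|v\|+\|\dot x\|+\|\dot\si\|\le G^{C}\max\big\{|\dot\si_j|:\ j\notin\cB,\ G^{-C}\le|\lambda_j|\le G^{C}\big\}.\]
\end{lemma}

\begin{proof}
Label $j\notin\cB$ flat if $|\lambda_j|>G^{C_1}$, and pinned otherwise. The system of this pattern has an inverse of norm at most $G^{C_2}$, with $C_2$ independent of $C_1$. By \eqref{tv}, the actual $v$ solves it with right sides $t_j\lambda_j^{-3}$ at flat indices and $\lambda_j^3v_j$ at pinned ones.

For $C_1\gg C_2$, the terms with $|\lambda_j|\notin[G^{-C_1},G^{C_1}]$ are absorbed. The others equal $\lambda_j^2\dot\si_j$. This bounds $v$, and \eqref{tv} bounds $\dot x$ and $\dot\si$.
\end{proof}

\begin{lemma}\label{conv}
With positive probability all $x_j$ and $n_j$ converge.
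\end{lemma}

\begin{proof}
Take $K$ large and then $m$ large, and set $m_i=K^im$. Stop at the first time $\tau$ at which some $\eta_j$ equals $e^{-m_{N+1}}$. By Lemma \ref{escape} this happens before the exit. For some $i\le N$, none of the $N$ numbers $\max_{t\le\tau}\log(1/\eta_j)$ lies in $(m_i,m_{i+1})$. Let $\cB$ be the set of $j$ for which this number is at most $m_i$. With probability at least $3/4$, the following three statements hold.

\begin{itemize}
\item At time $\tau$, all $\|n_j\|$ and $\|x_j\|$ are at most $e^m$. This follows from Lemma \ref{frame} and \eqref{poly}.
\item At time $\tau$, $|\cD|\ge e^{-\sqrt Km_i}$ for all patterns with ordinary set $\cB$. To see this, fix $i$ and the pattern, and stop earlier if an ordinary index reaches $\eta=e^{-m_i}$. At that time $\mathbb E\log^+|\cD|\le Cm_i$, by Lemma \ref{frame}. Since $\log|\cD|$ is a submartingale, also $\mathbb E\log^-|\cD|\le Cm_i$. So the failure probability is at most $C/\sqrt K$.
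\item After $\tau$, each $\si_j$ with $j\notin\cB$ has quadratic variation at most $e^{-Km_i}$. Indeed, it has already come within $e^{-Km_i}$ of a line that it cannot cross.
\end{itemize}

Let $\Xi$ consist of all $x_j,n_j$ and of $\si_j,\lambda_j$ for $j\in\cB$. Suppose $\Xi$ stays within $\exp(-K^{2/3}m_i)$ of $\Xi(\tau)$. Then Lemma \ref{dom} applies with $G=2e^{\sqrt Km_i}$. Since $\dot n_j=v_ju_j$ and $\lambda_j=\det(n_j,x_j,n''(\si_j))$, it gives
\[\|\dot\Xi\|\le e^{C\sqrt Km_i}\max_{j\notin\cB}|\dot\si_j|.\]
So the quadratic variation of $\Xi$ in this ball is at most $e^{-Km_i/2}$. By Doob's inequality, with positive probability $\Xi$ never leaves the ball. It then converges.
\end{proof}

\begin{proposition}\label{fuchs}
The bound \eqref{F} is impossible.
\end{proposition}

\begin{proof}
On the event of Lemma \ref{conv}, let $\cB$ be the set of indices that do not escape. It is proper. The determinants with ordinary set $\cB$ and the functions $Q(u_j)=\lambda_j^2q(\si_j)$ converge, and almost surely their limits are nonzero. By Lemma \ref{dom} there are $K$ and an event of probability $p_0>0$ on which, at all late times,
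\begin{equation}\label{last}
\|\dot\si\|\le K\max\big\{|\dot\si_j|:\ j\text{ escapes},\ K^{-1}\le|q(\si_j)|\le K\big\}.
\end{equation}

Take $R$ large and then $\eta_0$ small. Follow each $\si_j$ that reaches $\eta=\eta_0$ from its first visit to that level. Outside an event of probability $p_0/4$, each of them stays in $\eta\le R\eta_0$, and each one that escapes gains quadratic variation at least $\eta_0^2/R$.

The Green function of the strip modulo $2\pi$ is $O(\eta)$. So the expected quadratic variation that they gain in $\{\eta\le R\eta_0,\ K^{-1}\le|q|\le K\}$ is at most $C\int_0^{R\eta_0}\eta\,p(\eta)\,d\eta$. By Lemma \ref{row} this is $o(\eta_0^2)$ along a sequence $\eta_0\to0$.

Now start at the moment when the last escaping index first reaches $\eta_0$. By \eqref{last}, from then on every index gains only $o(\eta_0^2)$, with probability at least $p_0/2$. This contradicts the lower bound $\eta_0^2/R$ for that last index.
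\end{proof}

\subsection{Completion of the proof of Theorem \ref{main}}

Analyticity is part of Proposition \ref{param}. Suppose $\Omega$ is not an ellipse. By Proposition \ref{pole}, $q$ and $g$ are holomorphic for $|\im\si|<H$. Proposition \ref{growth} and \eqref{natural} give (1) and the second half of (2). Proposition \ref{fuchs} gives the first half. \qed

\appendix
\section{Analyticity}\label{appA}

We prove Proposition \ref{param}, adapting the strategy of \cite{O1,O2}. Integrability is used only through the following consequence of lying on an invariant graph:
\begin{equation}\label{loop}
\text{an orbit with small angles that returns to its starting point is periodic.}
\end{equation}

\subsection{The boundary}

Any $2\pi$-periodic function $u$ defines a curve, possibly not closed, by $s'=\sqrt{|C_0|}\,e^{-u}$ and $\kappa s'=e^{u/2}$. For this curve $\si$ is a Lazutkin parameter. Our table has $u=\log q$.

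Fix a large $p$. Suppose $u$ is bounded in $C^p$, either on $\R$ or holomorphically on a strip of half-width at least $1/l$. In the second case the estimates below hold on a strip narrower by $C/l^2$.

In the Lazutkin parameter, consecutive steps satisfy $h_{j+1}=h_j+O(h_j^4)$, with a smooth remainder \cite{La}. So for large $l$ there is an $l$-step orbit from $\theta$ to $\theta+2\pi$. Its steps are $2\pi/l+O(l^{-3})$ and its vertices are $\theta+2\pi j/l+O(l^{-2})$, with errors in $C^2$. Let $W_l(\theta)$ be the length of the arc minus the length of this orbit.

By stationarity, we may hold the vertices fixed when varying $u$ by $v$. The first variation of arc minus chord over a step $[\si,\si+h]$ is
\[\sqrt{|C_0|}\,h^3\int_0^1\Big(\tfrac14\tau(1-\tau)-\tfrac12(\tau-\tfrac12)^2+O(h)\Big)v(\si+\tau h)\,d\tau .\]
The two terms come from the variations of $\kappa s'$ and of $s'$. This kernel has first Fourier coefficient $-3/(8\pi^2)\neq0$. Sum over the steps and use the argument of $v$ as the variable of integration. A fixed multiple $F_l(u)$ of $l^2\widehat W_l(l)$ then satisfies
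\begin{equation}\label{rowest}
dF_l(u)v=\frac1{2\pi}\int_0^{2\pi}(1+\beta_l)\,v\,e^{-il\theta}d\theta,\qquad\|\beta_l\|_{C^1}\le C/l .
\end{equation}
We have $F_l=0$ for constant $u$, and also for our table by \eqref{loop}.

Let $\rho=1/N$. Choose $A$, independent of $N$, such that
\begin{equation}\label{ind}
|\hat u(j)|\le Aj^{-p-2}e^{-\rho j}
\end{equation}
for $0<j<N$. Assume \eqref{ind} for $j<m$, where $m\ge N$. Then the partial Fourier sums of degree $j<m$ are uniformly bounded in $C^p$ on the strips of half-width $\rho+1/j$. Adding the modes one at a time and shifting the contour in \eqref{rowest}, we get for $l\ge m$
\[|F_l(u_{<m})|\le\frac Cl\sum_{j<m}\frac{j^{-p-2}e^{-\rho j}}{l-j}\,e^{-(l-j)(\rho+1/j)}\le Cl^{-p-3}e^{-\rho l}\log l .\]
On $\R$, \eqref{rowest} gives $0=F_l(u)=F_l(u_{<m})+\hat u(l)+O(l^{-1}\|u_{\ge m}\|_{L^2})$. Summing squares over $l\ge m$ and absorbing the last term,
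\[\|u_{\ge m}\|_{L^2}\le Cm^{-p-5/2}e^{-\rho m}\log m .\]
For large $N$ this gives \eqref{ind} for $j=m$. So $u$ is analytic.

\subsection{The conjugacy}

Now $T$ is analytic in $(\si,\lambda)$ across $\lambda=0$. Truncate the interpolating Hamiltonian \cite{Me,MM} and take its action-angle variables. For any $P$ we obtain analytic coordinates $(\theta,\om)$ in which the area form is $\beta(\om)\,d\theta\wedge d\om$ and $T=\mathcal S+O(\om^P)$, where $\mathcal S(\theta,\om)=(\theta+\om,\om)$.

We run the usual quadratic iteration near $\rho\le|\om|\le2\rho$, for small $\rho$. Write $T=\mathcal S^{1/2}\circ F\circ\mathcal S^{1/2}$. Here $F$ is exact symplectic, with generating function $G$, and $|G|\le\eps$ for $|\im\theta|<y-|\im\om|/2$ and $\om$ in an annulus. Let $d$ be the allowed loss of width, let $N=d^{-1}\log(1/\eps)$, and let $\cK$ denote fixed powers of $N/(d\rho)$. The Fourier modes $G_m$ with $|m|>N$ contribute $\cK\eps^2$.

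Let $0<|m|\le N$, and let $\om_j=2\pi j/m$ lie at distance at least $d$ inside the annulus. For each $\theta$, the implicit function theorem gives $\om=\om_j+O(\cK\eps)$, holomorphic in $\theta$, whose orbit returns to its starting point after $|m|$ bounces. By \eqref{loop} this orbit is periodic for real $\theta$, and hence for all $\theta$. So the increments of the action sum to zero:
\[\sum_{i=0}^{|m|-1}G_\theta\big(\theta+(i+\tfrac12)\om_j,\om_j\big)=O(\cK\eps^2),\qquad\text{whence}\quad|G_m(\om_j)|\le\cK\eps^2e^{-|m|(y-2d)} .\]

Subtract from $G_m$ the function
\[\sum_jG_m(\om_j)\,\frac{\sin(m(\om-\om_j)/2)}{m(\om-\om_j)/2}.\]
This changes $G$ by $\cK\eps^2$ for $|\im\theta|<y-3d-|\im\om|/2$. The difference is divisible by $2i\sin(m\om/2)$. By the maximum principle, the quotient is at most $\cK\eps e^{-|m|(y-2d)}$ on an annulus narrower by $2d$.

So the cohomological equation $W\circ\mathcal S^{1/2}-W\circ\mathcal S^{-1/2}=G-G_0$ is solved up to $\cK\eps^2$, with $|W|\le\cK\eps$ for $|\im\theta|<y-3d$. Conjugate by the time-one map of $W$, and absorb $G_0$ into the twist by reparametrizing $\om$. The new error is $\cK\eps^2$.

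With $d_i=\gamma\rho2^{-i}$ and $P$ large, the iteration converges. It gives a bounded conjugacy on each small annulus, over a strip of fixed width. Conjugacies to $\mathcal S$ are unique up to $\theta\mapsto\theta+a(\om)$. Normalized so that $\si-\theta$ has mean zero, they glue over a punctured disc and extend to $\om=0$. Uniqueness and the reversal $\lambda\mapsto-\lambda$ give the parities. \qed

\section{Chains of reflections}\label{appB}

We prove Proposition \ref{alg}. Consider two maps $x,x'$ into $\{Q=1\}$ with nonzero Jacobians and $x\neq\pm x'$. The reflection law \eqref{refl} says that $\det(x,x',d(x+x'))=0$. In words, $[x+x']$ moves on a curve, the \emph{mirror}, and the line through $[x]$ and $[x']$ is tangent to it. This condition and its nondegeneracy are preserved by differential embeddings.

Let $E_m\subset K_m$ be the differential fields generated by $\om,x_0,x_m$ and by $\om,x_0,\dots,x_m$. Fix a generic real $\theta_*$. Near $(\theta_*,0)$, any finitely many given nonzero elements of $K$ have zeros and poles only on $\{\om=0\}$. Let $\mathcal U$ be a small neighbourhood with that line removed. In an affine chart, write the curve $[n]$ as the graph of $f(z)$, where $f''\neq0$.

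\begin{lemma}\label{rigid}
Let $x_0(u),\dots,x_m(u)$ be a holomorphic deformation of $x_0,\dots,x_m$ through chains of reflections, which continues along paths in $\mathcal U$ for small $u$. Suppose $x_0(u)=x_0$ and $x_m(u)=x(\theta+(m+au)\om,\om)$. Then the deformation is constant and $a=0$.
\end{lemma}

\begin{proof}
Continue the chain over the segment $|\theta-\theta_*|\le2m\om_1$, $\om=\om_1$, for a small $\om_1>0$. All $m$ mirrors become graphs over a common interval, which contains the vertices of the chains issued from $(\theta_*,\om)$ for $0<\om\le\om_1$.

If the mirrors are not all undeformed, they are the graphs of $f+u^df_j+O(u^{d+1})$, with some $f_j\not\equiv0$. By analytic continuation, successive reflection in them sends $x_0$ to $x_m(u)$ whenever $|u|^d\ll|\om|^2$.

Put $u^d=\tau\om^2$ and let $\om\to0$. A point at vertical distance $h$ from the graph has its point of tangency at horizontal distance $\sqrt{2h/f''}$, to leading order. Reflection moves the point by twice that amount and preserves $h$ to leading order. Comparing total displacements gives
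\[\sum_{j=1}^m\sqrt{1+\tau\tilde f_j}=m\qquad\text{for small }\tau,\]
where $\tilde f_j$ is $f_j$ times a common nonvanishing function. So all power sums of the $\tilde f_j$ vanish, and hence all $f_j$ vanish. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{alg}(i)]
Let $z_j$ be the abscissa of $[n_j]$. As a field, $K_m$ is generated over $E_m$ by the $x_j$, $z_j$ and $f^{(i)}(z_j)$. For $i\ge2$, the $i$-th derivative of $x_m$ has the form
\[\sum_jf^{(i+1)}(z_j)\,(dz_j)^i\,w_j+\text{terms with lower derivatives of }f,\qquad w_j\ne0 .\]
The covectors $dz_j$ are pairwise independent, since at $\om=0$ they are multiples of $d\theta+(j-\frac12)d\om$. So their $i$-th powers are independent for $i\ge m$. Hence $K_m$ is a finitely generated field extension of $E_m$.

Finitely many generators therefore satisfy an integrable rational total differential system, on a variety defined over $E_m$. Shrinking $\mathcal U$, we may assume that the variety and the system are regular along our solution. If the fibres had positive dimension, the Frobenius theorem would give a nonconstant deformation as in Lemma \ref{rigid}, with $a=0$. So $K_m$ is algebraic over $E_m$.
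\end{proof}

\begin{proof}[Proof of Proposition \ref{alg}(ii)]
Suppose the embedding $\phi$ is not the identity. After a shift, $\phi$ moves $x_1$ and fixes $x_j$ for $j\le0$ and $j>m$, where $m\geq1$. Near $(\theta_*,0)$, the map $x'=\phi(x_1)$ is a Puiseux series in $\om$. It is a reflection of $x_0$. It differs from $x_1$, and also from $x_{-1}=\phi(x_{-1})$.

The lines joining $[x_0]$ to $[x']$ form a one-parameter family, the tangents to the mirror. At $\om=0$ they pass through $[n(\theta)]$. They are not constant there, since $[n]$ is not a line. If they were tangent to $[n]$, the mirror would be $[n]$, and $x'$ would be $x_{\pm1}$.

So they cross $[n]$ transversally at a generic point, and they foliate a neighbourhood of it. Hence $x'$ is a meromorphic function of $x_0$. In particular it is even in $\om$.

The involution $\om\mapsto-\om$ exchanges $x_j$ with $x_{-j}$ and fixes $x'$. Let $E$ be the differential field generated by $\om$ and the $x_j$ with $|j|>m$. Over $E$, the element $x'$ is conjugate to $x_1$, and therefore also to $x_{-1}$. So $x_1$ and $x_{-1}$ satisfy the same algebraic differential equations over $E$.

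Shifting, we see that all the pairs $(x_0,x_{m+2i})$, $i\ge0$, satisfy the same algebraic differential equations over $\C(\om)$. Substitute $(x_0,x(\theta+(m+u)\om,\om))$ into one of these equations. Each Taylor coefficient in $\om$ is a polynomial in $u$ that vanishes at $u=0,2,4,\dots$. So the equation holds for all $u$.

By (i), $K_m$ is a finite extension of $E_m$. The implicit function theorem therefore deforms $x_1,\dots,x_{m-1}$ along with $u$, keeping all their relations. This contradicts Lemma \ref{rigid} with $a=1$.
\end{proof}

\end{document}
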